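\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,parskip}

\theoremstyle{plain}
\newtheorem*{Theo}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem*{Defi}{Definition}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem*{Rema}{Remarks}

\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\mult}{mult}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\aA}{\mathscr{A}}
\newcommand{\Top}{\mathcal{T}}
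\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{A growth gap for compact quantum homogeneous spaces.\\ Ergodic actions of $G_q$ near the classical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be a simply connected compact Lie group of arbitrary rank. We prove that the spectral multiplicities of an ergodic action of $G_q$ either are bounded by the classical dimensions, or grow exponentially at a rate bounded below in terms of $G$ alone. The second case is impossible for $q$ close to $1$. For such $q$ we deduce that every quantum homogeneous space of $G_q$ is of coideal type, up to matrix coefficients and a twist coming from the maximal torus. The main ingredient is a theorem on commuting normal integer matrices, which extends to all ranks the gap above $2$ in the set of norms of graphs.
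\end{abstract}

AMS 2020 \emph{Mathematics subject classification}: 17B37; 20G42; 46L67; 43A25

\section*{Introduction}

A quantum homogeneous space for a compact quantum group is a unital C$^*$-algebra on which the quantum group acts ergodically. This paper concerns the quantum homogeneous spaces of the Drinfeld--Jimbo deformations $G_q$, where $G$ is a simply connected compact Lie group and $0<q<1$.

For an ergodic action of $G$ itself, R.~H{\o}egh-Krohn, M.~Landstad and E.~St{\o}rmer~\cite{HLS} proved that the invariant state is a trace, and that the multiplicity of an irreducible representation never exceeds its dimension. After deformation the multiplicities remain finite~\cite{Boc}, but J.~Bichon, A.~De Rijdt and S.~Vaes~\cite{BDV} found actions of $\SU_q(2)$ for which they grow exponentially. K.~De Commer and M.~Yamashita~\cite{DCY1,DCY2} then classified all quantum homogeneous spaces of $\SU_q(2)$ by weighted graphs. They observed that the exotic examples disappear before $q$ reaches $1$: on some interval $(q_0,1)$ there remain, up to Morita equivalence, only the coideals listed by R.~Tomatsu~\cite{Tom}. Their proof uses the list of graphs of norm at most $2$, and the resulting fact that no graph has norm slightly larger than $2$.

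In higher rank the graph is replaced by a family of commuting normal matrices, and no comparable list is available. Results have been obtained for particular classes of actions. S.~Neshveyev and M.~Yamashita~\cite{NY} showed that the dimension-preserving unitary fiber functors on $\Rep(G_q)$ come from the maximal torus $T$. M.~Hoshino~\cite{Hos} showed that a quantum homogeneous space is induced from $T$ if it contains $C(T\backslash G_q)$ and has a tracial state. In both cases the hypotheses exclude exponential growth from the outset. We show that, near the classical limit, exponential growth is excluded automatically.

Write $P$ for the weight lattice, $V_\lambda$ for the irreducible representation with highest weight $\lambda$, and $\mult_\lambda(\X)$ for its multiplicity in a quantum homogeneous space $C(\X)$.

\begin{Defi}
The \emph{growth exponent} of $\X$ is
\[
h(\X)=\inf\{c\geq 0\mid \mult_\lambda(\X)=O(e^{c|\lambda|})\}.
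\]
\end{Defi}

\begin{Defi}
For a unitary $2$-cocycle $\sigma$ on $P$, let $C(G_q)_\sigma$ be the deformation of $C(G_q)$ by $\sigma$ along the left translations by $T$ (see Section~\ref{SecNear}). We say that $\X$ is of \emph{twisted coideal type} if, for some $k$ and $\sigma$, there is a unital equivariant embedding
\[
C(\X)\subseteq M_k(\C)\otimes C(G_q)_\sigma,
\]
where $G_q$ acts trivially on $M_k(\C)$.
\end{Defi}

\begin{Theo}[Theorems~\ref{TheoGrowth} and~\ref{TheoNear}]
Let $G$ be a simply connected compact Lie group. There are constants $h_0>0$ and $0<q_0<1$, depending only on $G$, with the following properties.
\begin{enumerate}
\item For every $0<q<1$ and every quantum homogeneous space $\X$ of $G_q$, either $\mult_\lambda(\X)\leq\dim V_\lambda$ for all $\lambda$, or $h(\X)\geq h_0$.
\item For $q_0<q<1$, every quantum homogeneous space of $G_q$ is of twisted coideal type. In particular it has a tracial state, and its multiplicities are bounded by the classical dimensions.
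\end{enumerate}
\end{Theo}

\begin{Rema}
\begin{enumerate}
\item No finiteness or amenability assumption is made on $\X$.
\item The restriction on $q$ is necessary for every $G$, and the twist is necessary as soon as the rank is at least two (Remark~\ref{RemSharp}).
\item The constants come from a compactness argument and are not explicit. For $\SU_q(2)$ one can arrange $k=1$ by an equivariant Morita equivalence~\cite{DCY2}. We do not decide whether this is possible in general.
\end{enumerate}
\end{Rema}

The source of the theorem is arithmetic. The joint spectrum of a $^*$-representation of the representation ring of $G$ is a subset of the complexified torus. Theorem~\ref{TheoGap} says that if the matrices have integer entries and the spectrum is close enough to $T$, then the spectrum lies in $T$. For $\SU(2)$ this is the known gap above $2$ for norms of graphs~\cite{GHJ} and of symmetric integer matrices~\cite{MS}. For $\SU(3)$ it says that a normal integer matrix of any size, whose spectrum lies within a certain fixed distance of the deltoid region $\{\Tr g\mid g\in\SU(3)\}$, has its spectrum in that region. The proof involves no enumeration of graphs. We magnify a hypothetical small excess by Adams operations and pass to a measure on a complexified solenoid. We then rule this measure out, using the extremal argument by which I.~Amemiya and T.~It\^o~\cite{AI} proved P.~Cohen's idempotent theorem.

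The paper is organized as follows. The \emph{first section} fixes conventions and recalls the integer matrices attached to an ergodic action. The \emph{second section} proves the spectral gap, and the \emph{third section} deduces the gap for growth exponents. The next two sections treat actions of exponent zero. The \emph{fourth section} finds a positive integer eigenvector for their matrices, and the \emph{fifth section} uses it to construct a trace on which the torus acts almost ergodically, in the sense that the fixed point algebra of the associated quotient is finite-dimensional. The \emph{sixth section} completes the proof of the theorem and gives an application to fusion categories.

\section{Preliminaries}

Let $G$ be a nontrivial simply connected compact Lie group, with maximal torus $T$, weight lattice $P$, Weyl group $W$ and simple roots $\alpha_i$. Let $N$ be the number of positive roots and $\rho$ their half sum. We normalize the invariant inner product on $P\otimes\R$ so that the short roots of each simple factor have squared length $2$. The representation ring of both $G$ and $G_q$ is $R=\Z[P]^W$, with involution $(e^\lambda)^*=e^{-\lambda}$. We write $\chi_U\in R$ for the character of $U$, and $\chi_\lambda$ for that of $V_\lambda$. The conjugate $\bar V_\lambda$ has lowest weight $-\lambda$.

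For $U_q(\mathfrak g)$ we follow~\cite[Section~2.4]{NT}. Thus $q_i=q^{(\alpha_i,\alpha_i)/2}$, the generator $K_i$ acts on vectors of weight $\lambda$ by $q^{(\lambda,\alpha_i)}$, and
\[
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\qquad F_i^*=K_i^{-1}E_i,\qquad \hat\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i.
\]
The quantum dimension of $V_\lambda$ is the sum of $q^{(2\rho,\nu)}$ over its weights $\nu$, so
\begin{equation}\label{EqQdim}
\dim_qV_\lambda\leq q^{-2|\rho||\lambda|}\dim V_\lambda .
\end{equation}

A \emph{quantum homogeneous space} $\X$ is a unital C$^*$-algebra $C(\X)$ with an injective continuous coaction $\alpha\colon C(\X)\to C(\X)\otimes C(G_q)$ whose fixed points are the scalars. It has a unique invariant state $\omega$, which is faithful. The spectral subspaces span a dense $^*$-subalgebra $\aA$, on which $U_q(\mathfrak g)$ acts.

A \emph{covariant representation} is a Hilbert space $\K$ with a unital $^*$-representation of $C(\X)$ and a unitary representation $v$ of $G_q$, such that $v(a\otimes 1)v^*=\alpha(a)$. For $a\in\aA$ and a $G_q$-finite vector $\xi$ this gives
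\begin{equation}\label{EqLeibniz}
F_i(a\xi)=F_i(a)K_i^{-1}\xi+aF_i\xi .
\end{equation}
If $U\in\Rep(G_q)$, then $\K\otimes U$ is again covariant, with $C(\X)$ acting on the first factor. Let $(\K_y)_{y\in J}$ be representatives of the irreducible covariant representations. Their finite direct sums form the Hilbert space version of the module category of~\cite{DCY1}. The following facts are standard, cf.~\cite{Boc,Tom,DCY1,DCY2}.

\begin{Prop}\label{PropMatrices}
Each $\K_y\otimes U$ is a finite direct sum of irreducible covariant representations. Let $\Gamma_U(y,z)$ be the multiplicity of $\K_z$ in it.
\begin{enumerate}
\item The map $\chi_U\mapsto\Gamma_U$ extends to a unital $^*$-homomorphism $\Gamma\colon R\to B(\ell^2J)$, and $\|\Gamma_U\|\leq\dim_qU$.
\item The GNS representation of $\omega$ is an irreducible covariant representation $\K_o$, and
\[
\dim\Hom_{G_q}(U,\K_y)=\Gamma_U(o,y).
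\]
In particular $\mult_\lambda(\X)=\Gamma_{V_\lambda}(o,o)$, and for each $y$ there is $U$ with $\Gamma_U(o,y)\geq1$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $(r,\bar r)$ be a standard solution of the conjugate equations for $U$. The partial trace $\End(\K_y\otimes U)\to\End(\K_y)=\C$ satisfies the Pimsner--Popa inequality, so its domain is finite-dimensional. The antilinear Frobenius map
\[
\mathcal J_{yz}\colon\Mor(\K_z,\K_y\otimes U)\to\Mor(\K_y,\K_z\otimes\bar U),\qquad f\mapsto(f^*\otimes1)(1\otimes\bar r),
\]
is invertible, its inverse being given by the same formula with $r$. Hence $\Gamma_{\bar U}$ is the transpose of $\Gamma_U$. In Hilbert--Schmidt norms,
\[
\sum_z\|\mathcal J_{yz}\|_2^2=\sum_y\|\mathcal J_{yz}^{-1}\|_2^2=\dim_qU,\qquad \Gamma_U(y,z)\leq\|\mathcal J_{yz}\|_2\|\mathcal J_{yz}^{-1}\|_2 .
\]
The Cauchy--Schwarz inequality now gives $\|\Gamma_U\|\leq\dim_qU$. Multiplicativity is clear.

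An invariant unit vector in a covariant representation $\K$ defines the state $\omega$. Thus $\Mor(\K_o,\K)$ is the space of invariant vectors of $\K$. Taking $\K=\K_o$ and $\K=\K_y\otimes\bar U$ proves the second assertion.
\end{proof}

\section{A spectral gap for integral representations}

In this section we only use that $W$ is a finite group of isometries of the lattice $P$.

\begin{Def}
An \emph{integral representation} of $R$ is a unital $^*$-homomorphism $\Gamma\colon R\to B(\ell^2J)$, for some nonempty set $J$, such that all matrix entries $\Gamma(f)(y,z)$ are integers.
\end{Def}

Put $s_\lambda=\sum_{w\in W}e^{w\lambda}\in R$ and $T_\C=\Hom(P,\C^\times)$. The complex characters of $R$ are the evaluations at the $W$-orbits in $T_\C$. An integral representation generates a commutative C$^*$-algebra, and we let $\Sp\Gamma\subseteq T_\C$ be the union of the orbits corresponding to its characters. This is a compact set. As these characters preserve the involution, every $t\in\Sp\Gamma$ is \emph{hermitian}, meaning that for some $w\in W$
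\begin{equation}\label{EqHerm}
\overline{t(\lambda)}=t(-w\lambda)\quad\text{for all }\lambda .
\end{equation}
Define $a(t)\in P\otimes\R$ by $|t(\lambda)|=e^{(a(t),\lambda)}$, and put
\[
h(\Gamma)=\max\{|a(t)|\mid t\in\Sp\Gamma\}.
\]
Then $h(\Gamma)=0$ if and only if $\Sp\Gamma\subseteq T$.

As in~\cite{EP}, we lift the spectral measures to the torus. Let $\mu_{yz}$ be the $W$-invariant complex measure on $\Sp\Gamma$ with $\int f\,d\mu_{yz}=\Gamma(f)(y,z)$ for $f\in R$. Each $\mu_{yy}$ is a probability measure, and
\begin{equation}\label{EqMoments}
\int t(\lambda)\,d\mu_{yz}(t)=\frac{\Gamma(s_\lambda)(y,z)}{|W|}\in\frac1{|W|}\Z .
\end{equation}

\begin{Theorem}\label{TheoGap}
There is $h_0>0$ such that every integral representation of $R$ satisfies $h(\Gamma)=0$ or $h(\Gamma)\geq h_0$.
\end{Theorem}

The part of the spectrum outside $T$ could have very small mass for every $\mu_{yy}$. Our first step shows that, by integrality, it is nevertheless visible at a single index after rescaling.

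\begin{Lem}\label{LemLocal}
There is a finite set $\Lambda_0\subseteq P$ with the following property. If $\Gamma$ is an integral representation and $L$ is a positive integer with $Lh(\Gamma)\geq1$, then
\[
\Bigl|\int t(L\lambda)\,d\mu_{yy}(t)\Bigr|>1\quad\text{for some }y\in J\text{ and }\lambda\in\Lambda_0 .
\]
\end{Lem}

\begin{proof}
Put $n=|W|$. By Newton's identities there is $C\geq1$ such that $n$ complex numbers have modulus at most $C$ whenever their first $n$ power sums have modulus at most $n^2$. Choose a finite set $\Lambda_1\subseteq P$ such that $\max_{\lambda\in\Lambda_1}(a,\lambda)>\log C$ for every vector $a$ with $|a|\geq1$. Let
\[
\Lambda_0=\{j(\lambda-w\lambda)\mid 1\leq j\leq n,\ \lambda\in\Lambda_1,\ w\in W\}.
\]
Suppose that the conclusion fails for $\Gamma$ and $L$. Take $\nu=Lj\lambda$ with $\lambda\in\Lambda_1$ and $1\leq j\leq n$, and put $B=\Gamma(s_\nu)$. We have
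\[
B^*B=BB^*=\sum_{w}\Gamma(s_{\nu-w\nu}),
\]
and by~\eqref{EqMoments} the diagonal entries of this matrix are at most $n^2$. The entries of $B$ are integers, so each row and column of $B$ has $\ell^1$-norm at most $n^2$. Hence $\|B\|\leq n^2$.

For $t\in\Sp\Gamma$ it follows that $|\sum_wt(Lw\lambda)^j|\leq n^2$ for $1\leq j\leq n$. Thus $(La(t),\lambda)\leq\log C$ for all $\lambda\in\Lambda_1$, and so $L|a(t)|<1$. This contradicts $Lh(\Gamma)\geq1$.
\end{proof}

The rescaled measures will converge on a larger space. Let $\Lambda=\Z[\frac12]\otimes P$, and
\[
\Xi=\{t\in\Hom(\Lambda,\C^\times)\mid |t(\lambda)|\leq e^{2|\lambda|}\text{ for all }\lambda\in\Lambda\}.
\]
With the topology of pointwise convergence, $\Xi$ is compact and metrizable. Its hermitian elements, defined by~\eqref{EqHerm}, form a closed $W$-invariant subset $Z$.

\begin{Lem}\label{LemUnique}
Let $\mu$ be a $W$-invariant probability measure on $Z$. If $g\in L^\infty(\mu)$ satisfies $\int t(\lambda)g(t)\,d\mu(t)=0$ for all $\lambda\in\Lambda$, then $g=0$.
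\end{Lem}

\begin{proof}
The functions $s_\lambda(t)=\sum_wt(w\lambda)$, $\lambda\in\Lambda$, span a unital algebra. It separates the $W$-orbits, since distinct characters of $\Lambda$ are linearly independent. On $Z$ we have $\overline{s_\lambda}=s_{-\lambda}$, so this algebra is dense in $C(Z/W)$.

Hence $\int t(\lambda)g(t)\varphi(t)\,d\mu(t)=0$ for all $\varphi\in C(Z/W)$. By invariance of $\mu$, the invariant function $t\mapsto\sum_w(wt)(\lambda)g(wt)$ vanishes almost everywhere. For almost every $t$ this holds for all $\lambda$ at once, and linear independence of characters then gives $g(t)=0$.
\end{proof}

The next proposition is the heart of the proof. The choice of an element of least norm among weak limits of translates is borrowed from~\cite{AI}.

\begin{Prop}\label{PropRigid}
Let $\mu$ be a $W$-invariant probability measure on $Z$ with $\int t(\lambda)\,d\mu(t)\in|W|^{-1}\Z$ for all $\lambda\in\Lambda$. Then $\mu$-almost every $t$ is unitary.
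\end{Prop}

\begin{proof}
Otherwise there are $w\in W$ and $\lambda_0\in\Lambda$ for which the set
\[
Y=\{t\in Z\mid t\text{ satisfies \eqref{EqHerm} with this }w,\text{ and }|t(\lambda_0)|\neq1\}
\]
has positive measure. Put $\beta=\lambda_0-w\lambda_0$, and $u_r(t)=t(r\beta)$ for $r\in\Z[\frac12]$. Then $u_ru_{r'}=u_{r+r'}$ and $e^{-2|r\beta|}\leq|u_r|\leq e^{2|r\beta|}$. Moreover,
\begin{equation}\label{EqOnY}
u_r(t)=|t(\lambda_0)|^{2r}\qquad(t\in Y).
\end{equation}

Let $S$ be the intersection, over all $\delta>0$, of the weak closures of $\{u_r\mid|r|<\delta\}$ in $L^2(\mu)$. This is a nonempty weakly compact set of functions bounded by $1$. It is closed under products, because multiplication by a bounded function is weakly continuous. Choose $g\in S$ of least $L^2$-norm. By~\eqref{EqOnY} we have $g=1$ on $Y$. Also
\[
f(\lambda)=\int t(\lambda)g(t)\,d\mu(t)
\]
lies in $|W|^{-1}\Z$ for every $\lambda\in\Lambda$, as it is a limit of moments of $\mu$.

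Take a strictly decreasing sequence $b_j\to0$ in $\Z[\frac12]$ such that $u_{b_j}$ converges weakly, say to $g'\in S$. Then $u_{b_j}g\to g'g$ weakly, while minimality gives
\[
\lim_j\|u_{b_j}g\|_2=\|g\|_2\leq\|g'g\|_2 .
\]
So the convergence is in norm. The positive numbers $r_j=b_j-b_{j+1}$ therefore satisfy $r_j\to0$ and $\|(u_{r_j}-1)g\|_2\to0$.

Fix $\lambda\in\Lambda$. For all dyadic $r\in[0,1]$,
\[
|f(\lambda+(r+r_j)\beta)-f(\lambda+r\beta)|\leq e^{2|\lambda|+2|\beta|}\|(u_{r_j}-1)g\|_2 .
\]
For large $j$ the right hand side is less than $|W|^{-1}$, so the left hand side is zero. With $k_j=\lfloor1/r_j\rfloor$, we obtain $f(\lambda+k_jr_j\beta)=f(\lambda)$ for all large $j$.

Let $g''$ be a weak limit point of the uniformly bounded sequence $u_{k_jr_j}$. We have just shown that $\int t(\lambda)(g''-1)g\,d\mu=0$ for every $\lambda$. By Lemma~\ref{LemUnique}, $(g''-1)g=0$. But $k_jr_j\to1$, so on $Y$ we have $g=1$ and $g''=|t(\lambda_0)|^2\neq1$. This is a contradiction.
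\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoGap}]
Suppose that $\Gamma_n$ are integral representations with $0<h(\Gamma_n)\leq1$ and $h(\Gamma_n)\to0$. Let $L_n$ be the power of $2$ with $1\leq L_nh(\Gamma_n)<2$. By Lemma~\ref{LemLocal}, after passing to a subsequence, there are a fixed $\lambda_1\in P$ and diagonal spectral measures $\mu_n$ of $\Gamma_n$ with $|\int t(L_n\lambda_1)\,d\mu_n|>1$. By~\eqref{EqMoments}, these numbers are at least $1+|W|^{-1}$.

Define $\Xi_k$ in the same way as $\Xi$, with $2^{-k}P$ in place of $\Lambda$. Then $\Xi$ is the projective limit of the compact spaces $\Xi_k$. When $2^k$ divides $L_n$, push $\mu_n$ forward to $\Xi_k$ by $t\mapsto t(L_n\,\cdot\,)$. Along a diagonal subsequence these measures converge for every $k$. The limits are compatible, so they define a $W$-invariant probability measure $\mu$ on $\Xi$.

The hermitian condition is closed in each $\Xi_k$. Since $W$ is finite, an element of $\Xi$ is hermitian once all its restrictions are. Hence $\mu$ is concentrated on $Z$. Its moments lie in $|W|^{-1}\Z$, and the moment at $\lambda_1$ has modulus larger than $1$. This contradicts Proposition~\ref{PropRigid}.
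\end{proof}

\section{Growth of $G_q$-homogeneous spaces}

We now identify $h(\Gamma)$ with a growth rate.

\begin{Lem}\label{LemNorm}
Let $\Gamma$ be an integral representation and $c\geq0$. Then $h(\Gamma)\leq c$ if and only if $\|\Gamma(\chi_\lambda)\|\leq e^{c|\lambda|}\dim V_\lambda$ for all dominant $\lambda$.
\end{Lem}

\begin{proof}
The weights of $V_\lambda$ have length at most $|\lambda|$, which gives the `only if' part.

Conversely, $s_\nu$ is a combination of the $\chi_\lambda$ with $|\lambda|\leq|\nu|$. The coefficients are bounded by $|W|$, by orthonormality of characters. So for fixed $\nu\in P$ and $t\in\Sp\Gamma$, the numbers $e^{-cn|\nu|}s_{n\nu}(t)$ grow at most polynomially in $n$. The function
\[
\sum_{n\geq0}s_{n\nu}(t)x^n=\sum_{w\in W}\frac1{1-t(w\nu)x}
\]
has a pole at $t(\nu)^{-1}$. Hence $|t(\nu)|\leq e^{c|\nu|}$ for all $\nu$, that is, $|a(t)|\leq c$.
\end{proof}

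\begin{Prop}\label{PropExponent}
Let $\Gamma$ be the integral representation associated with a quantum homogeneous space $\X$. Then
\[
h(\X)=h(\Gamma)\leq2|\rho|\log q^{-1}.
\]
\end{Prop}

\begin{proof}
The upper bound follows from Lemma~\ref{LemNorm}, Proposition~\ref{PropMatrices} and~\eqref{EqQdim}. Since $\mult_\lambda(\X)\leq\|\Gamma(\chi_\lambda)\|$, we also have $h(\X)\leq h(\Gamma)$.

Suppose that $\mult_\nu(\X)\leq Ce^{c|\nu|}$ for all $\nu$, where $c\geq0$, and put $B=\Gamma(\chi_\lambda)$. Decomposing $(\bar V_\lambda\otimes V_\lambda)^{\otimes n}$ gives
\[
\|B^n\delta_o\|^2\leq Ce^{2cn|\lambda|}(\dim V_\lambda)^{2n}.
\]
For each $y$ there is $U$ with $\delta_y\leq\Gamma_U\delta_o$ entrywise. The matrices commute and have nonnegative entries, so $\|B^n\delta_y\|\leq\|\Gamma_U\|\|B^n\delta_o\|$. As $B$ is normal, it follows that $\|B\|\leq e^{c|\lambda|}\dim V_\lambda$. Lemma~\ref{LemNorm} gives $h(\Gamma)\leq c$.
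\end{proof}

\begin{Theorem}\label{TheoGrowth}
Let $h_0$ be as in Theorem~\ref{TheoGap}, and put $q_0=\exp(-h_0/(2|\rho|))$. For $0<q<1$, every quantum homogeneous space $\X$ of $G_q$ satisfies exactly one of the following.
\begin{enumerate}
\item $h(\X)=0$, and $\mult_\lambda(\X)\leq\dim V_\lambda$ for all $\lambda$.
\item $h(\X)\geq h_0$.
\end{enumerate}
If $q>q_0$, the first alternative holds.
\end{Theorem}

\begin{proof}
Combine Theorem~\ref{TheoGap}, Proposition~\ref{PropExponent} and the case $c=0$ of Lemma~\ref{LemNorm}.
\end{proof}

\begin{Rem}
The dichotomy uses nothing about $G_q$ beyond its fusion rules. It holds, with the same $h_0$, for every compact quantum group having the fusion rules of $G$, where $\dim V_\lambda$ still means the dimension for $G$.
\end{Rem}

\section{Integer-valued dimension functions}

In this section and the next we assume that $h(\X)=0$, so that $\Sp\Gamma\subseteq T$.

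Common eigenvectors of the matrices $\Gamma_U$ play a central role in~\cite{Was,Tom}, where they are obtained from a trace or from a coideal embedding. Here we have to construct the eigenvector first, and we need it to be integral.

We use Cohen's idempotent theorem~\cite{Coh,AI}: \emph{a complex measure on $T$ with integer Fourier coefficients is a finite integer combination of measures $e^\gamma m_H$, where $\gamma\in P$ and $m_H$ is the normalized Haar measure of a closed subgroup $H$.}

\begin{Lem}\label{LemCohen}
There is a finite family $\mathcal H$ of closed subgroups of $T$ such that every $\mu_{oy}$, $y\in J$, is a finite complex linear combination of measures $e^\gamma m_H$ with $H\in\mathcal H$.
\end{Lem}

\begin{proof}
For a connected component $S$ of a closed subgroup, let $m_S$ be the uniform probability measure on $S$. These measures are mutually singular, because two distinct cosets of subtori meet in a set which is null for at least one of them. By~\eqref{EqMoments} and Cohen's theorem, $\mu_{oy}$ is a finite sum of nonzero terms $p_Sm_S$, with distinct $S$ and trigonometric polynomials $p_S$.

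The spectral measure $\mu_{oy}$ is absolutely continuous with respect to $\mu_{oo}$. So each $S$ which occurs in $\mu_{oy}$ is one of the finitely many which occur in $\mu_{oo}$. For each of these, choose a subgroup $H$ of which it is a component. Then $m_S$ is a trigonometric polynomial times $m_H$.
\end{proof}

\begin{Prop}\label{PropDim}
There is a function $d\colon J\to\{1,2,3,\ldots\}$ such that
\[
\sum_z\Gamma_U(y,z)d(z)=(\dim U)\,d(y)\qquad(U\in\Rep(G_q),\ y\in J).
\]
\end{Prop}

\begin{proof}
Let $\pi$ be a faithful unitary representation of $G$. Put $m=\dim G$, $V=(\pi\oplus\bar\pi)^{\oplus m}$ and $D=\dim V$. For $0<s<1$ consider the positive class function
\[
k_s(g)=|\det(1-s\pi(g))|^{-2m}=\sum_{n\geq0}\chi_{\mathrm{Sym}^nV}(g)\,s^n ,
\]
and put $\Phi_y(s)=\int k_s\,d\mu_{oy}$. This is a power series with nonnegative integer coefficients.

For a closed subgroup $H\subseteq T$, the integral $\int e^\gamma k_s\,dm_H$ is the Hilbert series of a module of covariants. This module is finitely generated over the finitely generated graded algebra $(\mathrm{Sym}\,V)^H$. By the Hilbert--Serre theorem the series is rational, with a denominator independent of $\gamma$. Lemma~\ref{LemCohen} thus gives a single nonzero $Q\in\Z[s]$ such that $Q\Phi_y\in\Z[s]$ for all $y$.

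Given $y$, choose $U_y$ with $\Gamma_{U_y}(o,y)\geq1$. Comparing nonnegative matrix entries, we get
\[
\int k_s\,d\mu_{yy}\leq\int k_s|\chi_{U_y}|^2\,d\mu_{oo}\leq(\dim U_y)^2\Phi_o(s).
\]
Let $\nu_s$ be the probability measure $k_s\mu_{oo}/\Phi_o(s)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{EqCS}
\Bigl|\frac1{\Phi_o(s)}\int fk_s\,d\mu_{oy}\Bigr|\leq(\dim U_y)\,\|f\|_{L^2(\nu_s)}\qquad(f\in R).
\end{equation}
In particular the rational function $\Phi_y/\Phi_o$ is bounded on $(0,1)$, so it has a limit $d_0(y)\geq0$ at $s=1$. If $Q\Phi_o$ vanishes to order $j$ at $1$, then
\[
d_0(y)=\frac{(Q\Phi_y)^{(j)}(1)}{(Q\Phi_o)^{(j)}(1)} .
\]
Hence the numbers $d_0(y)$ are rational, with a common denominator.

We claim that $\nu_s$ converges to the point mass at the identity as $s\to1$. Outside any neighbourhood of the identity, some eigenvalue of $\pi(g)$ stays away from $1$, so there $k_s=O((1-s)^{2m-D})$. On the other hand, $\Gamma_U(o,o)$ is at least the multiplicity of the trivial representation in $U$. Integrating over a ball of radius $1-s$ in $G$, we find
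\[
\Phi_o(s)\geq\int_Gk_s(g)\,dg\geq c(1-s)^{m-D}
\]
with $c>0$. This proves the claim.

Since $\sum_z\Gamma_U(y,z)\Phi_z(s)=\int\chi_{\bar U}k_s\,d\mu_{oy}$, applying~\eqref{EqCS} to $f=\chi_{\bar U}-\dim U$ shows that $d_0$ satisfies the required equations. From these and $d_0(o)=1$ we get $d_0(y)\geq1/\dim U_y>0$. It remains to clear the common denominator.
\end{proof}

\section{Toeplitz operators and traces}

We compress elements of $\aA$ to spaces of lowest weight vectors, as in Berezin--Toeplitz quantization. What matters is that for $q<1$ the errors are exponentially small. Related asymptotics appear in~\cite{VV} in rank one, and in~\cite{BGN} for quantum flag manifolds.

\subsection{Asymptotic estimates}

For $\lambda\in P$ put $\eps(\lambda)=\max_iq^{(\lambda,\alpha_i)}$. We say that a statement holds for \emph{deep} $\lambda$ if it holds whenever $\eps(\lambda)$ is small enough.

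Let $\K$ be a finite direct sum of the $\K_y$. Let $\Pi$ be the orthogonal projection onto the closed span of its lowest weight vectors, and $\K^\lambda$ the space of lowest weight vectors of weight $-\lambda$. For $a\in\aA$ of weight $\nu$, define
\[
\Top_\lambda(a)=\Pi a|_{\K^\lambda}\colon\K^\lambda\to\K^{\lambda-\nu}.
\]
In this subsection, implied constants and thresholds of depth do not depend on $\lambda$ or $\K$.

\begin{Lem}\label{LemBoson}
Let $\beta$ be a nonzero sum of simple roots. There is $c>0$ such that, for deep $\lambda$, every $\eta\in\bar V_\lambda$ of weight $-\lambda+\beta$ satisfies $\sum_i\|F_i\eta\|^2\geq c\|\eta\|^2$.
\end{Lem}

\begin{proof}
The defining relations give
\[
F_iF_j^*=q^{-(\alpha_i,\alpha_j)}F_j^*F_i+\delta_{ij}\frac{q_i^{-2}}{q_i^{-1}-q_i}(1-K_i^{-2}).
\]
Let $\xi$ be a lowest weight unit vector. The vectors $F_{i_1}^*\cdots F_{i_l}^*\xi$ with $\alpha_{i_1}+\cdots+\alpha_{i_l}=\beta$ span the weight space in question. The entries of their Gram matrix $A_\lambda$ are polynomials in the $q^{2(\lambda,\alpha_i)}$. So as $\eps(\lambda)\to0$, the matrix $A_\lambda$ tends to the matrix $A_\infty$ computed from the same relation with $K_i^{-2}$ omitted.

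This limiting relation is the $q$-boson relation of Kashiwara~\cite{Kas}, and $A_\infty$ is, up to a nonzero factor, the matrix of the standard pairing on the monomials in $U_q(\mathfrak n)_\beta$. That pairing is nondegenerate when $q$ is not a root of unity~\cite[8.30]{Jan}. Hence
\[
\operatorname{rank}A_\infty=\dim U_q(\mathfrak n)_\beta\geq\operatorname{rank}A_\lambda .
\]
It follows that the nonzero eigenvalues of $A_\lambda$ are bounded away from $0$ for deep $\lambda$.

Thus $\eta$ is a combination of the spanning vectors with coefficients $O(\|\eta\|)$. The shorter monomials also have bounded norm, so $\eta=\sum_iF_i^*\eta_i$ with $\|\eta_i\|=O(\|\eta\|)$. The lemma follows from $\|\eta\|^2=\sum_i\langle\eta_i,F_i\eta\rangle$.
\end{proof}

\begin{Lem}\label{LemComm}
Let $a\in\aA$ have weight $\nu$. For deep $\lambda$, the restriction of $\Pi a-a\Pi$ to the vectors of weight $-\lambda$ has norm $O(\eps(\lambda))$. Consequently, for any weight vector $b\in\aA$,
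\begin{equation}\label{EqMult}
\Top_{\lambda-\nu}(b)\Top_\lambda(a)=\Top_\lambda(ba)+O(\eps(\lambda)).
\end{equation}
\end{Lem}

\begin{proof}
For $\xi\in\K^\lambda$, equation~\eqref{EqLeibniz} gives $F_i(a\xi)=q^{(\lambda,\alpha_i)}F_i(a)\xi$. Let $V$ be the finite-dimensional $U_q(\mathfrak g)$-module generated by $a$. The isotypic components of $a\xi$ have type $\bar V_{\lambda-\gamma}$, with $\gamma$ a weight of $V$. Applying Lemma~\ref{LemBoson} for the finitely many relevant $\beta=\nu-\gamma$, we get
\[
\|(1-\Pi)a\xi\|=O(\eps(\lambda))\|\xi\|.
\]
The adjoint of the same estimate for $a^*$ bounds $\Pi a(1-\Pi)$.
\end{proof}

\begin{Lem}\label{LemTensor}
Let $a\in\aA^T$ be self-adjoint, and let $U\in\Rep(G_q)$ have weights $\nu_1,\ldots,\nu_l$, listed with multiplicity. For deep $\lambda$, there is a unitary
\[
(\K\otimes U)^\lambda\to\bigoplus_j\K^{\lambda+\nu_j}
\]
which intertwines $\Top_\lambda(a)$ and $\bigoplus_j\Top_{\lambda+\nu_j}(a)$ up to $O(\eps(\lambda))$.
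\end{Lem}

\begin{proof}
For deep $\lambda$ we have $\bar V_\lambda\otimes\bar U\cong\bigoplus_j\bar V_{\lambda+\nu_j}$, so the two spaces have the same finite dimension. Take an orthonormal basis $(\eta_j)$ of $U$ with these weights. For $\zeta=\sum_j\zeta_j\otimes\eta_j$ in $(\K\otimes U)^\lambda$, put $\Theta\zeta=(\Pi\zeta_j)_j$. This defines a contraction between the two spaces.

The equation $F_i\zeta=0$ reads
\[
\sum_jF_i\zeta_j\otimes K_i^{-1}\eta_j=-\sum_j\zeta_j\otimes F_i\eta_j .
\]
The vector $\zeta_j$ has weight $-\lambda-\nu_j$, and its isotypic components are of the types $\bar V_{\lambda+\nu_{j'}}$. So Lemma~\ref{LemBoson} gives
\[
\|\zeta_j\|\leq\|\Pi\zeta_j\|+C\sum_{j':\,\nu_{j'}>\nu_j}\|\zeta_{j'}\|,
\]
where $>$ is the dominance order. By downward induction, $\|\zeta\|\leq C'\|\Theta\zeta\|$. Hence $\Theta$ is invertible, with uniformly bounded inverse.

By Lemma~\ref{LemComm} for $\K\otimes U$ and for $\K$, the map $\Theta$ intertwines the two Toeplitz operators up to $O(\eps(\lambda))$. Both are self-adjoint, so $\Theta^*\Theta$ commutes with $\Top_\lambda(a)$ up to $O(\eps(\lambda))$. The same is then true of $(\Theta^*\Theta)^{-1/2}$, by the binomial series. The unitary $\Theta(\Theta^*\Theta)^{-1/2}$ has the required property.
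\end{proof}

\subsection{The limit trace}

\begin{Prop}\label{PropTrace}
If $h(\X)=0$, then $C(\X)$ has a $T$-invariant tracial state $\tau$ whose GNS image $\pi_\tau(C(\X))$ has finite-dimensional $T$-fixed point algebra.
\end{Prop}

\begin{proof}
Take $d$ from Proposition~\ref{PropDim}. Let the Toeplitz operators act on the finite-dimensional spaces $\mathscr H_\lambda=\bigoplus_y\K_y^\lambda$. On block diagonal operators, use the trace $\Tr_d=\sum_yd(y)\Tr_{\K_y^\lambda}$. By Propositions~\ref{PropMatrices} and~\ref{PropDim},
\begin{equation}\label{EqSize}
\dim\mathscr H_\lambda\leq\Tr_d(1)=d(o)\dim V_\lambda .
\end{equation}
Recall also that $\dim V_{n\rho}=(n+1)^N$.

\emph{Step 1: difference equations.} Let $\C[P]$ act on functions of $\lambda$ by $(e^\nu\varphi)(\lambda)=\varphi(\lambda+\nu)$. Let $\mathfrak a$ be the ideal generated by the elements $\chi_U-\dim U$, and $\mathfrak m$ the maximal ideal of the identity of $T_\C$. The identity is the only zero of $\mathfrak a$. Completing there and using exponential coordinates identifies $\C[P]/\mathfrak a$ with the coinvariant algebra of $W$, which vanishes in degrees above $N$. Hence
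\begin{equation}\label{EqIdeal}
\mathfrak m^{N+1}\subseteq\mathfrak a .
\end{equation}

For $a\in\aA^T$ put $\varphi_a(\lambda)=\Tr_d\Top_\lambda(a)$. When $a$ is self-adjoint, apply Lemma~\ref{LemTensor} to each $\K_y$, take traces, and sum with weights $d(y)$. Since $\sum_yd(y)\Gamma_U(y,z)=(\dim U)d(z)$, the result is
\[
((\chi_U-\dim U)\varphi_a)(\lambda)=O(\eps(\lambda)\dim V_\lambda).
\]
By linearity this holds for all $a\in\aA^T$. By~\eqref{EqIdeal}, for each $f\in\mathfrak m^{N+1}$ the sequence $(f\varphi_a)(n\rho)$ decays exponentially.

\emph{Step 2: the trace.} Taking $f=(e^\rho-1)^{N+1}$, we see that $\varphi_a(n\rho)$ is a polynomial in $n$ of degree at most $N$, up to an exponentially small error. Taking $f=(e^\rho-1)^N(e^\nu-1)$ gives $\varphi_a(n\rho+\nu)-\varphi_a(n\rho)=O(n^{N-1})$. So the limit
\[
\tau(a)=\lim_{n\to\infty}\frac{\varphi_a(n\rho+\nu)}{d(o)\,n^N}
\]
exists and is independent of $\nu\in P$. It satisfies $\tau(1)=1$ and $|\tau(a)|\leq\|a\|$, and therefore extends to a $T$-invariant state on $C(\X)$.

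If $a,b\in\aA$ have weights $\nu$ and $-\nu$, then~\eqref{EqMult} and the trace property of $\Tr_d$ give
\[
\varphi_{ba}(n\rho)=\varphi_{ab}(n\rho-\nu)+O(q^nn^N).
\]
Thus $\tau(ba)=\tau(ab)$, and $\tau$ is tracial.

\emph{Step 3: gaps in the spectrum.} Fix a self-adjoint $a\in\aA^T$, and let $\Sigma_\lambda$ be the spectrum of $\Top_\lambda(a)$ on $\mathscr H_\lambda$. Every $\nu\in P$ is a weight of some $U$, and $\K_y\otimes U$ is a sum of copies of the $\K_z$. So by Lemma~\ref{LemTensor}, for fixed $\nu$ the set $\Sigma_{\lambda+\nu}$ lies within $O(\eps(\lambda))$ of $\Sigma_\lambda$.

Summing a geometric series, all $\Sigma_{m\rho}$ with $m\geq n$ lie within $O(q^n)$ of $\Sigma_{n\rho}$. By~\eqref{EqSize}, the set
\[
\Sigma=\bigcap_n\overline{\bigcup_{m\geq n}\Sigma_{m\rho}}
\]
is covered by $O(n^N)$ intervals of length $O(q^n)$, for every $n$. Hence $\R\setminus\Sigma$ is dense.

\emph{Step 4: integrality.} Fix $x\in\R\setminus\Sigma$. For each $\nu$, the distance from $x$ to $\Sigma_{n\rho+\nu}$ is bounded below for large $n$. Put
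\[
r(\lambda)=\Tr_d\bigl(1_{(-\infty,x)}(\Top_\lambda(a))\bigr)\in\Z .
\]
For $\lambda=n\rho+\nu$ and large $n$, the perturbation in Lemma~\ref{LemTensor} moves no eigenvalue across $x$. The computation of Step~1 then gives exactly
\[
((\chi_U-\dim U)r)(n\rho+\nu)=0 .
\]
By~\eqref{EqIdeal}, the sequence $r(n\rho)$ is eventually an integer-valued polynomial of degree at most $N$. Its coefficient of $n^N$ lies in $\frac1{N!}\Z$.

By~\eqref{EqMult}, the distributions of $\Top_{n\rho}(a)$ for the normalized traces converge in moments to the distribution of $a$ for $\tau$. The latter is supported in $\Sigma$. Its mass on $(-\infty,x)$ is therefore
\[
\lim_n\frac{r(n\rho)}{d(o)\,n^N}\in\frac1M\Z,\qquad M=d(o)\,N!.
\]
This holds for a dense set of $x$, so the distribution of $a$ is supported on at most $M$ points.

The trace $\tau$ is faithful on $B=\pi_\tau(C(\X))$. Hence $\pi_\tau(a)$ has at most $M$ points in its spectrum. By density the same holds for every self-adjoint element of $B^T$, so $B^T$ is finite-dimensional.
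\end{proof}

\section{$G_q$-homogeneous spaces for $q$ close to $1$}\label{SecNear}

For a unitary $2$-cocycle $\sigma$ on $P$, let $C^*(P,\sigma)$ be the twisted group C$^*$-algebra. The torus acts on it so that the canonical unitary $u_\lambda$ has weight $\lambda$. Let $\mathrm{res}\colon C(G_q)\to C(T)$ be the restriction map. We define
\[
C(G_q)_\sigma=\overline{\mathrm{span}}\,\{u_\lambda\otimes f\mid(\mathrm{res}\otimes\id)\Delta(f)=e^\lambda\otimes f\}\subseteq C^*(P,\sigma)\otimes C(G_q).
\]
With the coaction $\id\otimes\Delta$, this is a quantum homogeneous space.

The next lemma is a form of the well-known description of ergodic actions of compact abelian groups.

\begin{Lem}\label{LemTorus}
Let $B$ be a nonzero unital $T$-C$^*$-algebra with $B^T$ finite-dimensional. For some $k$ and $\sigma$, there is a unital equivariant $^*$-homomorphism $B\to M_k(\C)\otimes C^*(P,\sigma)$, where $T$ acts trivially on $M_k(\C)$.
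\end{Lem}

\begin{proof}
Passing to a quotient, we may assume that $B$ has no nontrivial closed invariant ideals. Let $p$ be a minimal projection of $B^T$. Every weight vector $b\in Bp$ satisfies $b^*b\in\C p$.

Choose a maximal family of weight vectors $b_j\in Bp$, of weights $\nu_j$, with $b_i^*b_j=\delta_{ij}p$. The $b_jb_j^*$ are orthogonal projections in $B^T$, so the family has a finite size $k$. By maximality $(1-\sum_jb_jb_j^*)Bp=0$. Since $p$ generates $B$ as an ideal, $\sum_jb_jb_j^*=1$.

The weight vectors of $pBp$ are multiples of unitaries. So $pBp=C^*(P_0,\sigma_0)$ for a subgroup $P_0\subseteq P$ and a cocycle $\sigma_0$. The class of $\sigma_0$ is given by a character of $\bigwedge^2P_0$, and this extends to $\bigwedge^2P$. Hence $pBp$ embeds unitally and equivariantly in some $C^*(P,\sigma)$. The required map is
\[
b\mapsto\bigl(u_{\nu_i}(b_i^*bb_j)u_{\nu_j}^*\bigr)_{i,j}.\qedhere
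\]
\end{proof}

\begin{Theorem}\label{TheoNear}
Let $q_0$ be as in Theorem~\ref{TheoGrowth}, and let $q_0<q<1$. Then every quantum homogeneous space $\X$ of $G_q$ is of twisted coideal type, has a tracial state, and satisfies $\mult_\lambda(\X)\leq\dim V_\lambda$ for all $\lambda$. For arbitrary $0<q<1$, the same conclusions hold whenever $h(\X)<h_0$.
\end{Theorem}

\begin{proof}
In both cases Theorem~\ref{TheoGrowth} gives $h(\X)=0$ and the bound on multiplicities. Proposition~\ref{PropTrace} provides the trace. Together with Lemma~\ref{LemTorus}, it also provides a unital $T$-equivariant $^*$-homomorphism
\[
\pi\colon C(\X)\to M_k(\C)\otimes C^*(P,\sigma).
\]
The map $\theta=(\pi\otimes\id)\alpha$ is $G_q$-equivariant.

For $a\in\aA$, write $\alpha(a)=\sum_ja_j\otimes f_j$ with linearly independent $a_j$ of weights $\lambda_j$. Coassociativity gives $(\mathrm{res}\otimes\id)\Delta(f_j)=e^{\lambda_j}\otimes f_j$, while $\pi(a_j)\in M_k(\C)\otimes u_{\lambda_j}$. So $\theta$ takes values in $M_k(\C)\otimes C(G_q)_\sigma$.

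Applying the Haar state to the last leg of $\theta(a)$ gives $\omega(a)1$. As $\omega$ is faithful, $\theta$ is injective.
\end{proof}

\begin{Rem}
The algebra $C(G_q)_\sigma$ implements a monoidal equivalence between $G_q$ and its twist $G_q^\sigma$ by $\sigma$. Transporting actions along it as in~\cite{DRVV}, an algebra of twisted coideal type becomes an invariant subalgebra of $M_k(\C)\otimes C(G_q^\sigma)$. For $k=1$ this is a coideal of $G_q^\sigma$, which explains the terminology.
\end{Rem}

\begin{Rem}\label{RemSharp}
\begin{enumerate}
\item Each simple root gives a quantum subgroup $\SU_{q_i}(2)\subseteq G_q$. For small $q$ it has ergodic actions with exponentially growing multiplicities~\cite{BDV}. By Frobenius reciprocity, the induced actions of $G_q$ have positive growth exponent. They are not of twisted coideal type, since $V_\lambda$ has multiplicity $k^2\dim V_\lambda$ in $M_k(\C)\otimes C(G_q)_\sigma$.
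\item The counit maps $C(G_q)_\sigma$ onto $C^*(P,\sigma)$. In rank at least two, $\sigma$ can be chosen so that this quotient is not of type~I. Then $C(G_q)_\sigma$ is not Morita equivalent to any subalgebra of the type~I algebra $M_k(\C)\otimes C(G_q)$.
\end{enumerate}
\end{Rem}

At $q=1$, every finite subgroup of $G$ gives a tensor functor from $\Rep(G)$ to a fusion category. We finish by showing that for $q$ slightly smaller than $1$, only the torus produces such functors.

\begin{Cor}
For $q_0<q<1$, every unitary tensor functor from $\Rep(G_q)$ to a unitary fusion category factors, up to unitary monoidal isomorphism, through the restriction functor $\Rep(G_q)\to\Rep(T)$.
\end{Cor}

\begin{proof}
Let $\mathcal F$ be such a functor. The fusion matrices of the objects $\mathcal F(U)$ form an integral representation $\Gamma$. The norm $\|\Gamma(\chi_U)\|$ is the intrinsic dimension of $\mathcal F(U)$, which is at most $\dim_qU$. Lemma~\ref{LemNorm} and Theorem~\ref{TheoGap} give $h(\Gamma)=0$, so this dimension is at most $\dim U$.

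Equality holds, because the classical dimension is the smallest dimension function on the amenable fusion ring $R$. By~\cite{NY}, restriction to $T$ is universal among the unitary tensor functors on $\Rep(G_q)$ which induce the classical dimension function.
\end{proof}

\end{document}
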